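\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{a4wide}

\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\F{\mathbf F}
\def\T{\mathbf T}
\def\PP{\mathbf P}
\def\MM{\mathbf M}
\def\OO{\mathcal O}
\def\cA{\mathcal A}
\def\cF{\mathcal F}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cU{\mathcal U}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\m{\mathfrak m}
\def\n{\mathfrak n}
\def\dd{\mathfrak d}
\def\rr{\mathfrak r}
\def\fa{\mathfrak a}
\def\g{\mathfrak g}
\def\p{\mathfrak p}
\def\eps{\varepsilon}
\def\rhobar{\overline{\rho}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Frob{\mathrm{Frob}}
\def\Fil{\mathrm{Fil}}
\def\Sel{\mathrm{Sel}}
\def\Tan{\mathrm{Tan}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
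\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\begin{document}

\title{Two-adic Hecke Algebras and the Modular Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $d$, and let $E$ be a semistable modular elliptic curve over $F$ of conductor $\n$. Fix a real place of $F$. For each divisor $\dd$ of $\n$ there is exactly one quaternion algebra over $F$ of discriminant $\dd$ that is ramified at all the other real places. If it is split at the chosen place, an Eichler order of level $\n/\dd$ gives rise to a Shimura curve $X(\dd)$. Its Jacobian admits an optimal quotient map $\pi$ onto a curve isogenous to $E$, and the integer $\pi\circ\pi^{\vee}$ is the \emph{modular degree} $m_E(\dd)$. When $F=\Q$ and $\dd=1$, this is the degree of the optimal parameterization by $X_0(N)$.

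Calegari and Emerton \cite{CE} found necessary conditions for the classical modular degree to be odd. They suggested that these conditions reflect an $R=\T$ theorem for the representation $E[2]$, to which the Taylor--Wiles method does not apply. We prove such a theorem, over every totally real field, and we use it to find the exact power of $2$ dividing the modular degree.

Write $c_v$ for the valuation at $v$ of the minimal discriminant of $E$. We make two assumptions:
\begin{enumerate}
\item[(A)] $E(F)[2]=0$, and $c_v$ is odd for at least one prime $v\nmid 2$;
\item[(B)] every prime above $2$ at which $E$ is supersingular is unramified over $\Q$.
\end{enumerate}
The Tate module $T_2E$ has a distinguished line at each real place, at each prime dividing $\n$, and at each ordinary prime above $2$. Let $R_E$ be the ring classifying deformations of $E[2]$ \emph{together with these lines}, with cyclotomic determinant and with the same local shape as $T_2E$; the precise definition is in subsection~\ref{ss:rings}. If $\p$ is the kernel of the map $R_E\to\Z_2$ given by $T_2E$, put $\Phi_E=\p/\p^2$. This is the dual of a Selmer group for the adjoint representation of $T_2E$.

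\begin{theorem}\label{thm:degree}
Suppose that $E$ satisfies \emph{(A)} and \emph{(B)}, and that $X(\dd)$ is a curve.
\begin{enumerate}
\item The group $\Phi_E$ is finite, and
$$\ord_2 m_E(\dd)=\ord_2\#\Phi_E+\sum_{v\mid \n/\dd}\ord_2 c_v .$$
\item The degree $m_E(\dd)$ is odd if and only if all of the following hold:
\begin{enumerate}
\item $\n$ is prime,
\item $E$ has supersingular reduction at every prime above $2$,
\item $E(F_v)$ is connected for every real place $v$,
\item the narrow class number of $F$ is odd, and
\item the $2$-Selmer group $\Sel_2(E/F)$ is trivial.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{example}
Over $\Q$, the curve $X_0(11)$ satisfies all five conditions. The curves $35A$, $109A$, $37B$ and $43A$ of Cremona's tables violate (a), (b), (c) and (e) respectively, and their modular degrees are $2$, $4$, $2$ and $2$. Over $\Q(\sqrt5)$, with $\varphi=(1+\sqrt5)/2$, the curve
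$$y^2+\varphi y=x^3-\varphi x^2$$
has prime conductor of norm $41$, and its Shimura curve has genus one. As the theorem requires, it is supersingular at $2$, and its discriminant $\varphi^4(16\varphi-27)$ is totally negative.
\end{example}

\begin{remark}
Condition (B) is vacuous if $F$ has odd discriminant. The second half of (A) says that $E[2]$ is ramified at an odd prime, so for a given $F$ it excludes only finitely many Galois modules $E[2]$. For $F=\Q$ it excludes none, since no cubic field is unramified outside $2$.
\end{remark}

Watkins \cite{Watkins} conjectured that the classical modular degree is divisible by $2^r$, where $r$ is the Mordell--Weil rank. Special cases are proved in \cite{Yazdani,KK,KS}; the last of these treats curves of prime conductor, rank two and root number $+1$. Dummigan \cite{Dumm} showed, for a restricted class of curves, that the conjecture would follow from an $R=\T$ theorem (see also \cite{DK}). Combining his idea with theorem~\ref{thm:degree} gives the following.

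\begin{cor}\label{cor:selmer}
In the situation of theorem~\ref{thm:degree}, let $t\ge1$ be the number of primes $v\mid\n$ at which the reduction is split or $c_v$ is odd. Then $2^{t-1}\,\#\Sel_2(E/F)$ divides $m_E(\dd)$.
\end{cor}

We deduce these results from a theorem about Hecke algebras. Let $f$ be a Hilbert newform over $F$ of parallel weight two, trivial character and squarefree level $\n$. Let $\OO$ be the ring of integers of a finite extension of $\Q_2$ containing its Hecke eigenvalues $a_v(f)$, with uniformizer $\varpi$ and residue field $k$. Let $\rho_f:G_F\to\GL_2(\OO)$ be the associated representation, and $\rhobar$ its reduction. A prime $v\mid2$ not dividing $\n$ is \emph{ordinary} if $a_v(f)$ is a unit, and \emph{supersingular} otherwise. Our assumptions become:
\begin{enumerate}
\item[(A)] $\rhobar$ is absolutely irreducible, and is ramified at some prime $v_1\nmid 2$;
\item[(B)] every supersingular prime is unramified over $\Q$.
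\end{enumerate}
Let $\T$ be the $\OO$-algebra generated by all the Hecke operators on newforms of level $\n$, completed at the maximal ideal $\m$ of $f$. If the algebra of discriminant $\n$ is definite, then $X(\n)$ denotes its finite set of ideal classes modulo the centre, and we put $H=H^0(X(\n),\OO)_{\m}$. Otherwise $H^1(X(\n),\OO)_\m\cong H\oplus H$ for a $\T$-module $H$.

Let $R$ be the ring of those deformations of $\rhobar$ with cyclotomic determinant that are odd, Steinberg at $\n$, flat at the other primes above $2$, and unramified elsewhere, with the Frobenius eigenvalues at the Steinberg and ordinary primes adjoined. This ring does not record any lines. It is defined in subsection~\ref{ss:rings}, as is the analogue $\Phi_f$ of $\Phi_E$. Put $d_v=[F_v:\Q_2]$ if $v\mid2$ and $d_v=0$ otherwise, and set
$$e_v=1\ \text{ ($v$ real)},\qquad e_v=d_v+2\ \text{ ($v\mid\n$)},\qquad e_v=d_v+1\ \text{ ($v$ ordinary)}.$$
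Let $S_0$ be the set of places of these three kinds at which $\rhobar$ is trivial on the decomposition group.

\begin{theorem}\label{thm:main}
Suppose that $f$ satisfies \emph{(A)} and \emph{(B)}. Then:
\begin{enumerate}
\item the natural map $R\to\T$ is an isomorphism;
\item $\dim_k H/\m H=\prod_{v\in S_0}e_v$;
\item $\T$ has Cohen--Macaulay type $\prod_{v\in S_0}(2e_v-1)$, and it is a complete intersection if and only if $S_0$ contains no finite place;
\item the congruence ideal of $f$ in $H$ is the Fitting ideal of $\Phi_f$.
\end{enumerate}
\end{theorem}

When $F=\Q$, a theorem of Tate \cite{Tate} shows that the hypotheses hold for every non-Eisenstein maximal ideal above $2$. In particular the theorem covers the totally real representations singled out in \cite{CE}.

Most $2$-adic modularity lifting theorems \cite{Dick,KW,Kisin} assume that $\rhobar$ has insoluble image. Soluble images are treated by Allen \cite{Allen} and by Allen, Khare and Thorne \cite{AKT}, and the regular Fontaine--Mazur conjecture over $\Q$ at $2$ has recently been announced \cite{OAI}. These results concern points of characteristic zero, or reduced quotients. To compute a degree one must control the deformation ring and the module $H$ integrally. Three difficulties stand in the way of the method of \cite{Wiles,TW}.

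First, as Dummigan observed, when $\rhobar$ is dihedral there are dual Selmer classes that no Taylor--Wiles prime can detect. We detect them with primes $\ell$ at which $\rhobar(\Frob_\ell)$ is a non-trivial \emph{unipotent} element, and we let the determinant vary. (For odd residue characteristic, Thorne \cite{Thorne} meets a similar problem with auxiliary primes of Steinberg type.)

Second, one can raise the level at such a prime $\ell$. We have no bound on the rank of the resulting spaces of forms, so they cannot be patched in the usual way. However, one of the diamond operator parameters $y$ at $\ell$ factors in the deformation ring as $y=t\gamma$, where $t$ measures the monodromy at $\ell$ and $\gamma$ kills the forms new at $\ell$. A factor of a regular element is regular. We can therefore patch with respect to $t$ instead of $y$, and this removes the unwanted forms. This is the main new step.

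Third, the local deformation rings at the places of $S_0$ are singular. Remembering a line resolves the singularities, as in \cite{Kisin,KW,Snowden}, and the resolution is an isomorphism in codimension one. Manning \cite{Manning} showed, in odd characteristic, that self-duality can determine a patched module of rank one, and deduced a multiplicity formula of the kind in part~(2); see also \cite[\S4]{CG}, and \cite{BKM} for congruence modules in that setting. We use his idea on the resolution, where it says that the patched module is a square root of the canonical bundle. The congruence ideal is then generated by a Jacobian determinant.

Section~2 reduces the degree formula to theorem~\ref{thm:main}, which is proved in sections 3, 4 and~5. The rest of theorem~\ref{thm:degree} and corollary~\ref{cor:selmer} are proved in section~6. Section~7 comments on the cases that are left open.

\section{Reductions}

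\subsection{Notation}\label{ss:notation}
Let $S$ be the set of places dividing $2\n\infty$, and let $\eps$ be the $2$-adic cyclotomic character. We write $G_v$, $k_v$ and $\Frob_v$ for a decomposition group, the residue field, and an arithmetic Frobenius at $v$. Let $\g=M_2(k)$, with the adjoint action of $\rhobar$. Theorem~\ref{thm:main} is insensitive to enlarging $\OO$, and we do so whenever we need an eigenvalue.

The representation $\rhobar$ takes values in $\SL_2(k)$, and an element of this group has distinct eigenvalues exactly when its trace is non-zero. By Dickson's classification the image of $\rhobar$ is either dihedral of twice odd order, or conjugate to $\SL_2(\F_{2^r})$ with $r\ge2$. In the dihedral case let $K$ be the quadratic subextension of the field cut out by $\rhobar$. Inertia at $v_1$ is unipotent, so $K$ is ramified at $v_1$. Thus in both cases:
\begin{quote}
$(*)$ The field cut out by $\rhobar$ is linearly disjoint from every Galois pro-$2$ extension of $F$ that is unramified at $v_1$.
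\end{quote}

Let $B$ be the quaternion algebra attached to $\dd$. For an open subgroup $U$ of $\widehat B^\times$ that is compact modulo the centre, let $X_U$ be the associated finite set or Shimura curve (with its cusps, if it has any). For $\rr$ prime to $\n$, let $U(\rr)$ be the product of $\widehat F^\times$ and the adelic unit group of an Eichler order of level $\rr\n/\dd$. Then $X(\dd)=X_{U(1)}$; it need not be geometrically connected. At every level, $\m$ denotes the ideal generated by $\varpi$ and the operators $T_v-a_v(f)$ for $v$ prime to $\n$ and to the level. If $X_U$ is finite we use the pairing $\sum_x\phi(x)\phi'(x)/w_x$ on $H^0(X_U,\OO)$, where $w_x$ is the order of the stabilizer of $x$ in $B^\times/F^\times$.

Every eigenform we meet is an unramified twist of Steinberg at the primes dividing $\n$. It therefore comes from an abelian variety in the Jacobian of a Shimura curve, and its Galois representation satisfies local-global compatibility \cite{Ca2}. At $v\mid 2$ this abelian variety has purely toric reduction if $v\mid\n$, and good reduction otherwise. By \cite{Ca3}, these representations assemble into a representation over the localized Hecke algebra.

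If $X_U$ is finite, put $H(U)=H^0(X_U,\OO)_\m$. If $X_U$ is a curve, then $G_F$ and the Hecke algebra generate a $2\times2$ matrix algebra acting on $H^1(X_U,\OO)_\m$. We fix an element of $G_F$ with distinct eigenvalues on $\rhobar$, and let $H(U)$ be the summand belonging to one of them. Then $H^1(X_U,\OO)_\m\cong H(U)^2$ as Hecke modules. Freeness and self-duality pass from $H^1(X_U,\OO)_\m$ to $H(U)$ by the Krull--Schmidt theorem.

Let $N$ be a finite free $\OO$-module with an action of a commutative $\OO$-algebra. Suppose that the action on $N[1/2]$ is semisimple at a given character, and let $\pr$ be the projector onto the eigenspace. The \emph{congruence ideal} $\eta(N)$ is the annihilator of $\pr N/(N\cap\pr N)$. If $N$ has a perfect pairing for which the algebra is self-adjoint, then $\pr N$ and $N\cap\pr N$ are dual lattices.

\begin{lemma}\label{lem:elliptic}
Suppose that $B$ is a division algebra. There is a squarefree ideal $\rr$ prime to $2\n$, with $\tr\rhobar(\Frob_r)\ne0$ for all $r\mid\rr$, such that all stabilizers in $B^\times/F^\times$ have odd order at the level generated by $U(\rr)$ and the groups $B_v^\times$ for $v\mid(2,\dd)$. If $B$ is definite, the pairing on $H^0(X(\dd),\OO)_\m$ is perfect.
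\end{lemma}

\begin{proof}
An element of order two in a stabilizer is represented by some $b\in B$ of trace zero. Then $u=b^2\in F^\times$ is a non-square with even valuation at all odd primes. There are only finitely many such fields $F(\sqrt u)$. For each of them, $(*)$ provides an inert prime $r\notin S$ with $\tr\rhobar(\Frob_r)\neq0$. The element $b$ cannot lie in $F_r^\times$ times an Iwahori subgroup, because the eigenvalues of an element of an Iwahori subgroup are rational modulo $r$. We let $\rr$ be the product of these primes.

In the definite case, $\langle\phi,T_\rr\phi'\rangle$ is the pairing of two pullbacks to level $U(\rr)$, so it lies in $\OO$. Since $T_\rr$ is invertible at $\m$, the lattice $H^0(X(\dd),\OO)_\m$ is contained in its dual. The opposite inclusion is clear.
\end{proof}

We fix such an $\rr$ for the algebra of discriminant $\n$. The next argument is that of Ribet and Takahashi \cite{RT,Takahashi}.

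\begin{lemma}\label{lem:RT}
Theorem~\ref{thm:main} implies part~(1) of theorem~\ref{thm:degree}.
\end{lemma}

\begin{proof}
Take $f$ to be the newform of $E$, and $\OO=\Z_2$. By (A) the image of $\rhobar$ is $\GL_2(\F_2)$, so $f$ satisfies the hypotheses of theorem~\ref{thm:main}. Every curve isogenous to $E$ is linked to it by an isogeny of odd degree, so we may treat $E$ as optimal. All equalities in this proof are up to units of $\Z_2$.

For each $\dd\mid\n$, let $\delta(\dd)$ generate the congruence ideal of $f$ in $H^i(X(\dd),\Z_2)_\m$, where $i=\dim X(\dd)$. If $X(\dd)$ is a curve, the $f$-eigenlattice is $\pi^*H^1(E,\Z_2)$, and so $\delta(\dd)=m_E(\dd)$. If it is finite, give $\Z[X(\dd)]$ the diagonal pairing $\langle x,x\rangle=w_x$. By lemma~\ref{lem:elliptic} this pairing is perfect at $\m$, and $\delta(\dd)=\langle\phi,\phi\rangle$ for a primitive $f$-eigenvector $\phi\in\Z[X(\dd)]$.

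Let $X(\dd)$ be a curve and let $v\mid\n$. Put $\dd'=\dd v$ if $v\nmid\dd$, and $\dd'=\dd/v$ otherwise. We use the following description of the reduction at $v$ (\cite{Ribet} for $F=\Q$; \cite{Ca1,Rajaei,Nekovar} in general). The Jacobian of $X(\dd)$ is semistable. Its character group $\Xi$ is a saturated Hecke submodule of $\Z[X(\dd')]$, and the monodromy pairing is the restriction of the pairing above. If $v\nmid\dd$, the quotient by $\Xi$ is Eisenstein, so it vanishes at $\m$.

The map $\pi$ sends a generator of the character group of $E$ to $j\phi$ for some integer $j$. The embedding $\pi^\vee$ induces a surjection $p:\Xi\to\Z$. Functoriality of the monodromy pairing gives
$$\langle j\phi,x\rangle=c_v\,p(x)\quad(x\in\Xi),\qquad\text{and hence}\qquad j^2\delta(\dd')=c_v\,\delta(\dd).$$
The first equation shows that $j\mid c_v$. If $v\nmid\dd$ the pairing on $\Xi_\m$ is perfect, so $j=c_v$.

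Put $\mu(\dd)=\delta(\dd)\prod_{v\mid\dd}c_v$. We have shown that $\mu(\dd)=\mu(\dd v)$ whenever $X(\dd)$ is a curve and $v\nmid\dd$. Since $c_{v_1}$ is odd, we have also shown that $\mu(\dd)=\mu(\dd v_1)$ for every $\dd$ prime to $v_1$. Adding or removing $v_1$ interchanges curves and finite sets, so these two facts imply that $\mu$ is constant. Thus $m_E(\dd)=\delta(\n)\prod_{v\mid\n/\dd}c_v$, and $\delta(\n)=\#\Phi_E$ by theorem~\ref{thm:main}.
\end{proof}

From now until the end of section~5 we take $\dd=\n$, so that $H=H(U(1))$.

\section{Local conditions}

\subsection{$v$ is supersingular}\label{ss:ss}
Let $\Lambda_v$ be the ring classifying the finite flat lifts of $\rhobar|_{G_v}$. The $2$-divisible group of $f$ at $v$ has no \'etale or multiplicative part, and $F_v$ is unramified. Hence inertia has no trivial constituent on $\rhobar$, and every finite flat model of a lift is connected with connected dual. Even for the prime $2$, such group schemes are classified by Fontaine--Laffaille modules, and their generic fibre functor is fully faithful \cite{FL,Conrad}.

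For each of the $d_v$ embeddings of $k_v$, the module of a lift has a component that is free of rank two, with a filtration step of rank one. In adapted bases the module is given by $d_v$ invertible matrices, the divided Frobenius maps, and these can be deformed freely. So the lifting problem is unobstructed. If $D_v$ is the module of $\rhobar$, the flat classes $H^1_{\rm fl}\subset H^1(G_v,\g)$ fit into an exact sequence
\begin{equation}\label{eq:FL}
0\to H^0(G_v,\g)\to\Fil^0\End D_v\to\End D_v\to H^1_{\rm fl}\to0,
\end{equation}
whose middle terms have dimensions $3d_v$ and $4d_v$ over $k$. Therefore $\Lambda_v$ is a power series ring over $\OO$ in $4+d_v$ variables.

The determinant of the universal lift is $\eps$ times an unramified character. Let $\psi_v$ be the value of this character on $\Frob_v$. Up to a constant and inversion, $\psi_v$ is the product of the determinants of the matrices above, as one checks at points of characteristic zero. So $\psi_v-1$ may be taken as one of the variables. The trace of the crystalline Frobenius is likewise an element of $\Lambda_v$.

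\subsection{$v$ is real, Steinberg, or ordinary}\label{ss:lines}
For the other places of $S$ we define a ring $\Lambda_v$ and characters $\chi_1,\chi_2:G_v\to\Lambda_v^\times$ as follows.
\begin{enumerate}
\item If $v$ is real, then $\Lambda_v=\OO$ and $(\chi_1,\chi_2)=(\eps,1)$.
\item If $v\mid\n$, then $\Lambda_v$ is the power series ring in one variable carrying the universal unramified lift $\mu_v$ of the trivial character, and $(\chi_1,\chi_2)=(\eps\mu_v,\mu_v)$.
\item If $v$ is ordinary, then $\Lambda_v$ is the power series ring in two variables carrying the universal unramified characters $\mu_v',\mu_v$ whose values on $\Frob_v$ are congruent to $a_v(f)^{-1}$ and $a_v(f)$, and $(\chi_1,\chi_2)=(\eps\mu_v',\mu_v)$.
\end{enumerate}
For finite $v$ put $\psi_v=(\chi_1\chi_2\eps^{-1})(\Frob_v)$.

If $N$ is a $\Lambda_v$-module of finite length, let $Z_v(N)$ be the group of cocycles on $G_v$ with values in $N(\chi_1/\chi_2)$. In the ordinary case we require that the class come from the flat cohomology of the corresponding multiplicative group scheme over $\OO_{F_v}$. We have
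$$\#Z_v(N)=(\#N)^{e_v}.$$
This is clear if $v$ is real. If $v\mid\n$ it follows from Tate's Euler characteristic formula and the equality $H^2(G_v,N(1))=N$. If $v$ is ordinary it follows from the analogous formula in flat cohomology, where $H^2$ vanishes \cite[III.1]{Milne}. The functor $Z_v$ is left exact in the first two cases, and in the third it preserves injections and surjections. By counting, it is exact. Hence $Z_v(N)=Z_v\otimes N$ for a free $\Lambda_v$-module $Z_v$ of rank $e_v$.

Let $\cY_v$ be the $\Lambda_v$-scheme of pairs $(L,\rho)$, where $L$ is a point of $\PP^1$ and $\rho$ is a two-dimensional representation of $G_v$ which, in a basis adapted to $L$, has the form
\begin{equation}\label{eq:shape}
\begin{pmatrix}\chi_1&\chi_2\beta\\0&\chi_2\end{pmatrix},\qquad\text{with $\beta$ a section of $Z_v$}.
\end{equation}
The condition is independent of the basis, since $Z_v$ contains the coboundaries. Thus $\cY_v$ is a bundle of affine spaces of dimension $e_v$ over $\PP^1_{\Lambda_v}$. Its relative dimension over $\OO$ is $2$ if $v$ is real, and $4+d_v$ otherwise.

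\subsection{The deformation rings}\label{ss:rings}
Write $F\cap\Q(\mu_{2^\infty})=\Q(\zeta+\zeta^{-1})$, where $\zeta$ has order $2^m\ge4$, and put $\theta=2+\zeta+\zeta^{-1}$. Then $\theta$ is a totally positive non-unit dividing $2$, and the quadratic subextensions of $F(\mu_{2^\infty})/F$ are generated by square roots of $-1$ and $\pm\theta$. Let $\fa=\prod v^{n_v}$ be the non-square ideal of which $(\theta)$ is a $2$-power power. (If $F$ has odd discriminant, then $\theta=2$ and $\fa=(2)$.) Put
$$\Lambda=\Bigl(\widehat{\bigotimes}_{v\in S}\Lambda_v\Bigr)\Big/\Bigl(\prod_{v\mid2}\psi_v^{n_v}-1\Bigr).$$
Let $\cY$ be the product over $\Lambda$ of the schemes $\cY_v$. Let $\cA\subset H^0(\cY,\OO_\cY)$ be the $\Lambda$-algebra generated by the matrix entries of the tautological representations. Finitely many entries suffice, and together with the lines they give a closed immersion of $\cY$. So $\cY$ is projective over $\cA$. The representation $\rho_f$, with its distinguished lines, defines a point of $\cY(\OO)$. Let $A$ be the completion of $\cA$ at the maximal ideal below it. The dimensions found above give
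\begin{equation}\label{eq:dimA}
\dim A=4\#S-d .
\end{equation}

Let $R_S$ be the universal ring of deformations of $\rhobar$ unramified outside $S$ with determinant $\eps$. Fix a representative of the universal deformation. If $R^{\square}$ denotes the completed tensor product of the universal lifting rings at the places of $S$, we define
$$R=R_S\widehat\otimes_{R^{\square}}A .$$
Each newform belonging to $\T$ satisfies the local conditions, with $\mu_v(\Frob_v)$ equal to the Hecke eigenvalue at $v\mid\n$ and to the unit root at an ordinary prime. As $\T$ is reduced, we obtain a map $R\to\T$. It is surjective: the operators $T_v$ are traces of Frobenius for $v\notin S$, and they come from $\Lambda_v$ for $v\in S$.

Let $R_f$ be the completed local ring of $\cY\times_{\cA}\Spec R$ at the closed point given by $\rho_f$. It classifies deformations of $\rhobar$ with determinant $\eps$ that are unramified outside $S$ and flat at the supersingular primes, together with lifts of the distinguished lines for which (\ref{eq:shape}) holds. (A deformation problem with a line is also used in \cite{CE2}.) We put $\Phi_f=\p/\p^2$, where $\p$ is the kernel of $R_f\to\OO$. For the newform of $E$ and $\OO=\Z_2$, these are $R_E$ and $\Phi_E$.

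If $n_v$ is odd for some $v\nmid\n$, then $\Lambda$ is a power series ring over $\OO$. In this case we put $w=1$ and $W=\{1\}$. Otherwise $\prod\psi_v^{n_v}=w^2$, where
$$w=\pm\prod_{v\mid\n}\mu_v(\Frob_v)^{n_v}\prod_{v\nmid\n}\psi_v^{n_v/2},$$
with the sign chosen so that $w=1$ at $f$. In this case we put $W=\{1,w\}$. A superscript $+$ will denote the quotient by $w-1$. In both cases $\Lambda^+$ is a power series ring, and
$$\cY\cong\cY^+\otimes_\OO\OO[W],\qquad A\cong A^+[W].$$
When $W\ne1$ these isomorphisms are given by twisting, at one prime with $n_v$ odd, by the unramified character sending $\Frob_v$ to $w$. In that case $w$ acts on $H$, up to sign, by an Atkin--Lehner involution at primes above $2$. By lemma~\ref{lem:elliptic} this involution acts freely on $X_{U(\rr)}$. The cohomology of a curve in degrees $0$ and $2$ vanishes at $\m$, also with coefficients in $k$, so $H(U(\rr))$ is free over $\OO[W]$. Since $T_\rr$ is invertible on $H$, the module $H$ is a direct summand of $H(U(\rr))$. Hence \emph{$H$ is free over $\OO[W]$}.

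\begin{lemma}\label{lem:geometry}
Let $A'$ be a power series ring over $A^+$. Put $\cX=\cY\times_\cA\Spec A'$, and let $Y$ be its reduced closed fibre.
\begin{enumerate}
\item The scheme $\cX$ is regular and integral, and $A'$ is a domain. The map $\cX\to\Spec A'$ is an isomorphism over an open set $\cU\supset\Spec A'[1/2]$ whose complement has codimension at least two in both schemes.
\item We have $Y=(\PP^1_k)^{S_0}$, and the determinant of its conormal bundle has degree $2e_v$ on the factor indexed by $v$.
\item Let $\cL$ be a line bundle on $\cX$ whose degrees on the factors of $Y$ are non-negative. Then $H^i(\cX,\cL)=0$ for $i>0$, and $H^0(\cX,\cL)\otimes_{A'}k=H^0(Y,\cL)$. In particular $\cL$ is globally generated, and $H^0(\cX,\OO_\cX)=A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cU$ be the locus on which, for each $v$, some entry of some matrix $\rho(g)-\chi_2(g)$ with $g\in G_v$ is invertible. On this locus the line at $v$ is spanned by a column of that matrix. So the proper map $\cX\to\Spec A'$ is a closed immersion over $\cU$. By flat base change $A'$ injects into $H^0(\cX,\OO_\cX)$, so the map is an isomorphism over $\cU$.

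At a point of $\cX$ outside $\cU$ we have $\chi_1=\chi_2$ and $\beta=0$ for some $v$. The first equation forces $2=0$. The complement of $\cU$ thus has codimension at least $1+e_v\ge2$ in $\cX$, and its image has no larger dimension. The same observation about columns shows that the line at $v$ is constant on $Y$ if $v\notin S_0$. If $v\in S_0$ it is arbitrary. Hence $Y=(\PP^1)^{S_0}$, and $\cX$ is connected. It is regular because $\cY^+$ is smooth over $\Lambda^+$. This proves (1).

Let $v\in S_0$. Modulo the maximal ideal of $\Lambda_v$, the scheme $\cY_v$ is the vector bundle $Z_v\otimes\Hom(k^2/L,L)=\OO(-2)^{e_v}$ over $\PP^1_k$, and $Y$ lies over its zero section. So if $\cI$ is the ideal of $Y$, the bundle $\cN=\cI/\cI^2$ is an extension
$$0\to\OO_Y^{\,b}\to\cN\to\bigoplus_{v\in S_0}\OO_v(2)^{e_v}\to0 .$$
The trivial subbundle is spanned by parameters for $\Lambda^+$, for the places outside $S_0$, and for $A'$ over $A^+$. This proves (2).

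The entries of the matrices $\rho(g)-1$, for $g\in G_v$, span the sections of $\OO_v(2)^{e_v}$, because a cocycle is determined by its values. Hence the maximal ideal of $A'$ surjects onto $H^0(Y,\cN)$. Now $\cI^n\cL/\cI^{n+1}\cL=\cL\otimes\Sym^n\cN$ is filtered by line bundles of non-negative degrees. It therefore has no higher cohomology, and its sections are spanned by $H^0(Y,\cL)\cdot H^0(Y,\cN)^n$. Part (3) follows from the theorem on formal functions.
\end{proof}

\section{Auxiliary primes}

\subsection{The choice of primes}
Following \cite{KW}, we use primes that split in large subfields of
$$\Omega=F(\mu_{2^\infty},\theta^{1/2^\infty}).$$
The group $\Gal(\Omega/F(\mu_{2^\infty}))$ is procyclic, and $\sqrt\theta\in F(\mu_{2^\infty})$. So any subfield of $\Omega$ strictly containing $F(\mu_{2^\infty})$ contains $\theta^{1/4}$. The quartic extension $F(\theta^{1/4})/F$ has a real place, and so it is not Galois. It follows that $F(\mu_{2^\infty})$ is the largest abelian subextension of $\Omega/F$. The quadratic characters of $\Gal(\Omega/F)$ are thus spanned by the Kummer characters $\chi_{-1}$ and $\chi_\theta$. We regard these as classes in $H^1(G_F,\g)$ with scalar values.

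If $\rhobar(\Frob_\ell)$ has order two, we write $\mathfrak u_\ell\subset\g$ for the line spanned by the nilpotent matrix $1+\rhobar(\Frob_\ell)$.

\begin{prop}\label{prop:primes}
There exist an integer $q$ and elements $\sigma_1,\dots,\sigma_s\in G_\Omega$ with the following properties. Each $\rhobar(\sigma_i)$ has order two, and $\tr\rho_g(\sigma_i)\ne\pm2$ for every newform $g$ belonging to $\T$. For each $n\ge1$ there is a set $Q=Q'\sqcup Q''$ of $q$ primes not dividing $2\n\rr$, with $Q'=\{\ell_1,\dots,\ell_s\}$, such that:
\begin{enumerate}
\item every prime of $Q$ splits completely in $F(\mu_{2^{n+1}},\theta^{1/2^n})$;
\item for suitable Frobenius elements, $\rhobar(\Frob_{\ell_i})=\rhobar(\sigma_i)$, and $\Frob_{\ell_i}\to\sigma_i$ in $G_{F,S}$ as $n\to\infty$; for $\ell\in Q''$ we have $\tr\rhobar(\Frob_\ell)\ne0$;
\item the classes in $H^1(G_{F,S\cup Q},\g)$ that vanish at each $\ell\in Q''$ and come from $H^1(G_\ell,\mathfrak u_\ell)$ at each $\ell\in Q'$ lie in the span of $\chi_{-1}$ and $\chi_\theta$;
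\item if $C$ is the quotient of the ray class group of modulus $\prod_{\ell\in Q}\ell$ by $\fa$ and by $2^n$-th powers, then $C\cong(\Z/2^n)^{q-d+1}$, and generators of the groups $k_\ell^\times$ for $\ell\in Q'$ form part of a basis.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The dihedral case.} Choose a basis in which $\rhobar(G_K)$ is diagonal. Then $\g=\mathfrak h\oplus V$, where $\mathfrak h=\mathrm{Ind}_K^Fk$ consists of the diagonal matrices and the irreducible module $V$ consists of the antidiagonal ones. Let $F'$ be the field cut out by $\rhobar$. By $(*)$ we have $\Gal(F'\Omega/F)=\Gal(F'/F)\times\Gal(\Omega/F)$. This group has a normal subgroup of odd order with no invariants on $V$, so its cohomology with coefficients in $V$ vanishes.

Let $\xi$ be a non-zero class in the finite group $H^1(G_{F,S},V)$. By the last remark its values on $G_{F'\Omega}$ span $V$. We can therefore find $\sigma\in G_\Omega$ such that $\rhobar(\sigma)$ has order two and $\xi(\sigma)\notin(\sigma-1)V$. These are open conditions on $\sigma$. Each $\rho_g$ is irreducible and has a non-trivial unipotent element in its image, so the Zariski closure of its image contains $\SL_2$. Since $\Omega/F$ is soluble, every open subgroup of $G_\Omega$ has Zariski dense image in $\SL_2$. So the closed set on which $\tr\rho_g=\pm2$ has empty interior in $G_\Omega$, and we may choose $\sigma$ outside it for all $g$. Let $\sigma_1,\dots,\sigma_s$ consist of one such element for each $\xi$. By the Chebotarev theorem we can choose $Q'$ satisfying (1) and (2), and such that no non-zero class of $H^1(G_{F,S},V)$ vanishes at every prime of $Q'$.

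By Shapiro's lemma, $H^1(G_{F,S\cup Q'},\mathfrak h)=\Hom(G_{K,S\cup Q'},k)$. The order of this group is bounded independently of $n$. If a homomorphism $\chi$ in it is not in the span of $\chi_{-1}$ and $\chi_\theta$, then it is non-zero on $G_{K\Omega}$. Since $\rhobar(G_{K\Omega})$ is non-trivial of odd order, there is $\sigma\in G_{K\Omega}$ with $\chi(\sigma)\ne0$ and $\tr\rhobar(\sigma)\ne0$. We put into $Q''$ a prime with Frobenius close to $\sigma$ for each such $\chi$. We then add further primes satisfying (1) and (2) to make $\#Q$ independent of $n$.

Consider a class as in (3). It is unramified at $Q''$, and by the choice of $Q''$ its $\mathfrak h$-component lies in the span of $\chi_{-1}$ and $\chi_\theta$. In particular this component is unramified at each $\ell\in Q'$. The matrix $1+\rhobar(\Frob_\ell)$ has $\mathfrak h$-component $1$, so the class comes at $\ell$ from an unramified class of $H^1(G_\ell,\mathfrak u_\ell)$. Now $\g$ is free over the group ring of the group of order two generated by $\rhobar(\Frob_\ell)$, and so
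\begin{equation}\label{eq:norms}
\g^{\Frob_\ell}=(\Frob_\ell-1)\g .
\end{equation}
Hence the class vanishes at $\ell$. Its $V$-component then lies in $H^1(G_{F,S},V)$ and vanishes at $Q'$, so it is zero. This proves (3).

\emph{The insoluble case.} Here we take $s=0$. We have $H^1(\SL_2(\F_{2^r}),\g)=0$ \cite[lem.~42]{Dick}, and every non-zero submodule of $\g$ contains the scalars. So if $\xi\in H^1(G_{F,S},\g)$ is not in the span of $\chi_{-1}$ and $\chi_\theta$, the span of its values on $G_{F'\Omega}$ contains the scalars. If $\tr\rhobar(\sigma)\neq0$, then $(\sigma-1)\g$ does not contain the scalars. Thus some $\sigma\in G_\Omega$ with $\tr\rhobar(\sigma)\ne0$ has $\xi(\sigma)\notin(\sigma-1)\g$, and we choose $Q''$ by the Chebotarev theorem.

\emph{Proof of (4).} The group $\Gamma$ of elements of $F^\times$ that generate a power of $\fa$ is isomorphic to $\{\pm1\}\times\Z^d$. The elements $-1$ and $\theta$ are independent modulo squares, and they are $2^n$-th powers modulo each $\ell\in Q$. So the image of $\Gamma$ in $\prod_Qk_\ell^\times\otimes\Z/2^n$ has $d-1$ generators. Therefore $(\prod_Qk_\ell^\times)/\Gamma$ has a quotient isomorphic to $(\Z/2^n)^{q-d+1}$. This group embeds in the ray class group modulo $\fa$, so $C$ has such a quotient too.

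Let $\Gamma'\subset F^\times/F^{\times2}$ consist of the classes whose ideal is a square times a power of $\fa$. Let $C_0$ be the class group modulo squares and $\fa$. Then $\dim\Gamma'=d+1+\dim C_0$, and there is an exact sequence
$$\Gamma'\to\prod_{\ell\in Q}k_\ell^\times/k_\ell^{\times2}\to C/C^2\to C_0\to0 .$$
Suppose that $u\in\Gamma'$ is a square at every prime of $Q''$. By (\ref{eq:norms}), the scalar class $\chi_u$ satisfies the conditions in (3). So $\chi_u$ differs from a combination of $\chi_{-1}$ and $\chi_\theta$ by a coboundary in $\g$. The difference is a homomorphism that factors through $\Gal(F'/F)$ and is unramified at $v_1$, so it vanishes by $(*)$. Thus $u\in\langle-1,\theta\rangle$. It follows that $\dim C/C^2=q-d+1$, and that the factors indexed by $Q'$ inject into $C/C^2$.
\end{proof}

\subsection{Rings and modules of level $Q$}\label{ss:levelQ}
Fix $n$ and the corresponding set $Q$. For each $\ell\in Q$ choose a $G_\ell$-stable line in $\rhobar$; it is unique if $\ell\in Q'$. Choose also a Frobenius lift $\phi_\ell$ and a generator $\tau_\ell$ of tame inertia. Put
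$$D=C\times\prod_{\ell\in Q}(k_\ell^\times\otimes\Z/2^n)\cong(\Z/2^n)^{2q-d+1}.$$
Consider deformations $\rho$ of $\rhobar$ that are unramified outside $S\cup Q$ and framed at the places of $S$, together with $G_\ell$-stable lifts $L_\ell$ of the chosen lines. We require that $\eps^{-1}\det\rho$ factor through $C$, and that inertia act on $\rho/L_\ell$ through $k_\ell^\times\otimes\Z/2^n$. Let $R_n$ be the completed tensor product of their universal ring with $A$ over $R^\square$. These characters and the framing variables make $R_n$ an algebra over
$$P_n=\OO[D][[z_1,\dots,z_{4\#S-1}]].$$
To define the framing variables we use a representative of the universal deformation that lifts the one fixed in subsection~\ref{ss:rings}. Put
$$R_\infty=A[[x_1,\dots,x_{2q+1}]],\qquad h=4\#S+2q-d .$$
Then $P_n$ has $h$ generators over $\OO$, and $\dim R_\infty=h+1$ by (\ref{eq:dimA}).

\begin{lemma}\label{lem:generators}
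The $A$-algebra $R_n$ is a quotient of $R_\infty$.
\end{lemma}

\begin{proof}
Let $\mathfrak b_\ell\subset\g$ be the stabilizer of the chosen line. Let $H^1_Q\subset H^1(G_{F,S\cup Q},\g)$ consist of the classes that vanish at $S$ and come from $H^1(G_\ell,\mathfrak b_\ell)$ at each $\ell\in Q$. Write $h^0_v=\dim H^0(G_v,\g)$. For a given first order deformation, the stable lifts of the line at $\ell$ form a torsor under $H^0(G_\ell,\g/\mathfrak b_\ell)$ if there are any. This group has dimension $1$ for $\ell\in Q'$ and $0$ for $\ell\in Q''$. Counting the frames as well, we find that the relative tangent space has dimension at most
$$\dim H^1_Q+\sum_{v\in S}h_v^0-1+\#Q'.$$

For $\ell\in Q$ we have $h^0_\ell=2$ and $\dim H^1(G_\ell,\g)=4$. Identify $\g$ with its Tate dual by the trace form. If $\ell\in Q''$, the local condition is all of $H^1(G_\ell,\g)$. If $\ell\in Q'$, its annihilator is the image of $H^1(G_\ell,\mathfrak u_\ell)$, which is a line by (\ref{eq:norms}). So the dual Selmer group is the group in part (3) of proposition~\ref{prop:primes}. The Greenberg--Wiles formula \cite[\S2.3]{DDT} now gives
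$$\dim H^1_Q\le2-\sum_{v\in S}h^0_v+2\#Q''+\#Q',$$
and the total is at most $2q+1$.
\end{proof}

For $\ell\in Q$, write in a basis adapted to $L_\ell$
$$\rho(\phi_\ell)=\begin{pmatrix}\alpha&b\\0&X\end{pmatrix},\qquad\rho(\tau_\ell)=\begin{pmatrix}u_1&c\\0&u_2\end{pmatrix}.$$
The tame relation $\phi_\ell\tau_\ell=\tau_\ell^{N\ell}\phi_\ell$ gives $u_1^{N\ell}=u_1$ and
\begin{equation}\label{eq:factor}
b(u_1-u_2)=c\,(\alpha-\nu X),\qquad\text{where }\ \nu=\sum_{i+j=N\ell-1}u_1^iu_2^j .
\end{equation}
If $\ell=\ell_i\in Q'$, then $b$ is a unit. In this case we set
$$y_i=u_1/u_2-1,\qquad t_i=c,\qquad\gamma_i=(\alpha-\nu X)/(bu_2),\qquad X_i=X,$$
so that $y_i=t_i\gamma_i$. The element $u_1/u_2=(u_1u_2)u_2^{-2}$ comes from $D$. By part (4) of proposition~\ref{prop:primes}, these $s$ elements form part of a basis of $D$. We let $y_{s+1},\dots,y_h$ be the remaining basis elements minus $1$, together with the framing variables. For $i>s$ we put $t_i=y_i$ and $\gamma_i=1$. Finally let $\gamma=\prod\gamma_i$.

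We abbreviate $(t_1^j,\dots,t_h^j)$ to $(t^j)$, and similarly for $y$. Modulo $(y)$ we have $\nu=N\ell=\alpha X$, so
\begin{equation}\label{eq:gamma}
\gamma\equiv\text{unit}\cdot\prod_{i=1}^s(X_i^2-1)\pmod{(y)}.
\end{equation}
Modulo $(t)$ the determinant is $\eps$, and $\rho$ is unramified at $Q$. At $\ell\in Q''$ this follows from (\ref{eq:factor}), because $\alpha-\nu X$ is a unit there. A stable line for an unramified representation with non-scalar reduction is the same thing as a root of the characteristic polynomial of Frobenius. Therefore
\begin{equation}\label{eq:Rn}
R_n/(t)=R_n^\dagger:=R[X_1,\dots,X_s]\big/\bigl(X_i^2-\tr\rho(\Frob_{\ell_i})X_i+N\ell_i\bigr).
\end{equation}

\begin{lemma}\label{lem:modules}
There is an $R_n$-module $M_n$ with the following properties.
\begin{enumerate}
\item It is finite free over $P_n$, and it is isomorphic to $\Hom_{P_n}(M_n,P_n)$ as an $R_n$-module.
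\item The quotient $M_n/(y)$ contains $H_n^\dagger:=H\otimes_RR_n^\dagger$ as an $R_n$-submodule, and $\gamma$ maps $M_n/(y)$ into $H_n^\dagger$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_0=U(\rr\prod_Q\ell)$. Define a surjection $U_0\to D$ as follows. A central idele goes to its class in $C$. A unit with diagonal entries $(a_\ell,d_\ell)$ modulo $\ell$ goes to $([d_\ell]_\ell,(a_\ell/d_\ell)_\ell)$. Let $U_1$ be the kernel. For each $\ell\in Q''$, localize $H(U_1)$ at the eigenvalue of the Hecke operator $U_\ell$ given by the quotient of $\rhobar$ by the chosen line. For each $r\mid\rr$, localize it at one of the two eigenvalues of $\rhobar(\Frob_r)$. Let $M_n$ be obtained from the result by adjoining the framing variables.

The group $D$ acts freely on $X_{U_1}$ by lemma~\ref{lem:elliptic}, and the localized cohomology of $X_{U_0}$ with coefficients in $k$ lies in a single degree. So $M_n$ is free over $P_n$, and $M_n/(y)$ is the corresponding localization of $H(U_0)$. Let $w_0$ be the Atkin--Lehner element at the primes dividing $\rr\prod_Q\ell$. The map $g\mapsto\mathrm{nrd}(g)^{-1}gw_0$ induces an automorphism of $X_{U_1}$. Twisting the natural perfect pairing by it makes all the Hecke and diamond operators self-adjoint. This will prove (1) once we show that $R_n$ acts through these operators and the framing variables.

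The Hecke operators away from $\rr$ and $Q$, together with the centre, generate a reduced algebra. It carries a deformation $\rho$ of $\rhobar$. The conditions at $S$ can be checked at points of characteristic zero, as in subsection~\ref{ss:rings}. No form that occurs is Steinberg at $r\mid\rr$, since $\tr\rhobar(\Frob_r)\ne0$; so $\rho$ is unramified there.

Let $\ell\in Q$. Define $U_\ell$ using the uniformizer corresponding to $\phi_\ell$, and let $u\in k_\ell^\times\otimes\Z/2^n\subset D$ correspond to $\tau_\ell$. We claim that
$$\det(\rho(\phi_\ell)-U_\ell)=0,\qquad\bigl(\rho(\tau_\ell)-u^{-1}\det\rho(\tau_\ell)\bigr)\bigl(\rho(\phi_\ell)-U_\ell\bigr)=0 .$$
This may be checked on each automorphic representation. Its component at $\ell$ is a tame principal series or a twist of Steinberg. Suppose first that it is a principal series whose two characters agree on inertia. Then $\rho(\tau_\ell)$ is the scalar $u$, which gives the second identity, and the first is the Cayley--Hamilton theorem for $U_\ell$. In the other cases $U_\ell$ and $u$ are diagonalizable. Their eigenvalues are the values on $\phi_\ell$ and $\tau_\ell$ of a quotient character of $\rho|_{G_\ell}$, and both identities follow. Since $\rhobar(\phi_\ell)$ is not scalar, the image of $\rho(\phi_\ell)-U_\ell$ is a direct summand of rank one. By the claim it is $G_\ell$-stable, and $\phi_\ell$ and $\tau_\ell$ act on the quotient by $U_\ell$ and $u$. Taking this summand for $L_\ell$ gives the action of $R_n$, with $X$ acting as $U_\ell$.

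It remains to prove (2). Let $\ell$ be a prime in $Q$ or dividing $\rr$, and let $w_\ell$ be the Atkin--Lehner involution at level $U_0$. The image of $U_\ell+w_\ell$ consists of classes pulled back from the level with $\ell$ removed. We have
$$U_\ell^2-1=U_\ell(U_\ell+w_\ell)-(U_\ell+w_\ell)w_\ell .$$
So the product of all the operators $U_\ell^2-1$ maps $H(U_0)$ into the submodule generated by $H$ under the $U_\ell$. By the linear independence of oldforms, this submodule is obtained from $H$ by freely adjoining a root of $X^2-T_\ell X+N\ell$ for each $\ell$. After our localization it becomes $H_n^\dagger$, by Hensel's lemma, and the factors $U_\ell^2-1$ with $\ell\notin Q'$ become units. Now use (\ref{eq:gamma}).
\end{proof}

\section{Patching}

\subsection{Modules of unbounded rank}
Put
$$R^\dagger=R[X_1,\dots,X_s]\big/\bigl(X_i^2-\tr\rho(\sigma_i)X_i+1\bigr),\qquad H^\dagger=H\otimes_RR^\dagger .$$
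Modulo any fixed power of the maximal ideal, these agree with $R_n^\dagger$ and $H_n^\dagger$ for all large $n$. The rank of $M_n$ over $P_n$ may grow with $n$, but the next result shows that this does no harm. We use an ultrafilter, as in \cite{Scholze}.

\begin{prop}\label{prop:patch}
There are elements $t_1,\dots,t_h$ of the maximal ideal of $R_\infty$, and a faithful $R_\infty$-module $M_\infty$, such that, with $P=\OO[[t_1,\dots,t_h]]$:
\begin{enumerate}
\item $M_\infty$ is finite free over $P[W]$, and $M_\infty\cong\Hom_P(M_\infty,P)$ as $R_\infty$-modules;
\item $R_\infty/(t)\cong R^\dagger$ as $A$-algebras, and $M_\infty/(t)\cong H^\dagger$ compatibly.
\end{enumerate}
In particular $R_\infty$ is finite over $P$.
\end{prop}

\begin{proof}
Fix surjections $R_\infty\to R_n$ and a non-principal ultrafilter $\cF$ on the positive integers. ``For most $n$'' will mean for a set of $n$ in $\cF$. Put
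$$\MM=\varprojlim_j\ \prod_{\cF}M_n/(\varpi^j,y^j).$$
For fixed $j$ and large $n$, the module $M_n/(\varpi^j,y^j)$ is free over the finite ring $\OO[y]/(\varpi^j,y^j)$. So $\MM$ is the completion of a free $\OO[[y]]$-module, possibly of infinite rank. The ring $\prod_nR_n$ acts on it. In particular we have commuting operators $t_i$ and $\gamma_i$ on $\MM$, with $y_i=t_i\gamma_i$.

\emph{Step 1: regularity.} Call a family of commuting operators on $\MM$ \emph{regular} if every subfamily has vanishing higher Koszul homology. Equivalently, each member is injective on the quotient of $\MM$ by any set of the others. Any powers of $\varpi,y_1,\dots,y_h$ form a regular family. Suppose that $(a_0,\dots,a_h)$ is regular and $a_0=a'a''$. For any subset $I$ of $\{1,\dots,h\}$, the operator $a_0$ is injective on $\MM/(a_i)_{i\in I}$, and hence so is $a'$. By the long exact sequence of Koszul homology, $(a',a_1,\dots,a_h)$ is regular. We may thus replace the members of a regular family by factors, one at a time.

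It follows that $(\varpi,t_1,\dots,t_h)$ is regular. It also follows, again changing one variable at a time, that for all $m,j\ge1$ the map
\begin{equation}\label{eq:inject}
\gamma^j:\ \MM/(\varpi^m,t^j)\longrightarrow\MM/(\varpi^m,y^j)
\end{equation}
is injective. Indeed, if $\gamma_i$ is injective on a module $N$, then $\gamma_i^j:N/t_i^jN\to N/y_i^jN$ is injective.

\emph{Step 2: finiteness.} By lemma~\ref{lem:modules}, the image of $\gamma$ on $M_n/(y)$ has rank at most that of $H^\dagger$. So (\ref{eq:inject}) shows that $\MM/(\varpi,t)$ is finite. By regularity, $N_j=\MM/(\varpi^j,t^j)$ is then finite and free over $\OO[t]/(\varpi^j,t^j)$. It is isomorphic to $M_n/(\varpi^j,t^j)$ for most $n$.

Lift the elements $t_i\in R_n$ to the compact ring $R_\infty$, and let $t_i\in R_\infty$ be the limit of these lifts along $\cF$. It acts on each $N_j$ as the operator already called $t_i$. So $M_\infty=\varprojlim N_j$ is an $R_\infty$-module that is finite free over $P$.

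\emph{Step 3: self-duality.} The ring $\OO[y]/(\varpi^j,y^j)$ is Gorenstein. So for large $n$, lemma~\ref{lem:modules} shows that the $R_\infty$-module $M_n/(\varpi^j,y^j)$ is isomorphic to its Pontryagin dual. The same then holds for the image of multiplication by $\gamma^j$. By (\ref{eq:inject}), this image is $N_j$ for most $n$. Thus $M_\infty$ and $\Hom_P(M_\infty,P)$ are isomorphic modulo $(\varpi^j,t^j)$ for every $j$. The sets of such isomorphisms are finite, so we can choose them compatibly.

\emph{Step 4: the quotient by $(t)$.} Since $\tr\rho_g(\sigma_i)\ne\pm2$ for all $g$, the operator $\prod(X_i^2-1)$ is invertible on $H^\dagger[1/2]$. By (\ref{eq:gamma}), the determinant of $\gamma$ on $H_n^\dagger$ therefore has bounded valuation for large $n$. We have
$$\gamma H_n^\dagger\subset\gamma\bigl(M_n/(y)\bigr)\subset H_n^\dagger .$$
So the non-zero elementary divisors of $\gamma$ on $M_n/(y)$ have valuation less than some $m$ independent of $n$. On the other hand, by (\ref{eq:inject}) with $j=1$, the image of $\gamma$ on $M_n/(\varpi^m,y)$ is free over $\OO/\varpi^m$ for most $n$. For these $n$ the non-zero elementary divisors must be units. Hence $\gamma(M_n/(y))$ is saturated, and so it equals $H_n^\dagger$.

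Applying (\ref{eq:inject}) once more, for every $m$, we obtain $M_\infty/(t)\cong H^\dagger$. Here $R_\infty$ acts on $H^\dagger$ through the limit $R_\infty\to R^\dagger$ of the surjections $R_\infty\to R_n^\dagger$. Since $H$ is free over $\OO[W]$, Nakayama's lemma and a comparison of ranks show that $M_\infty$ is free over $P[W]$.

\emph{Step 5: faithfulness.} The module $M_\infty$ has depth $h+1=\dim R_\infty$. The ring $R_\infty=R_\infty^+[W]$ is reduced, and by lemma~\ref{lem:geometry} its components correspond to the characters of $W$. Freeness over $P[W]$ shows that each component lies in the support, so $M_\infty$ is faithful.

For each $j$, the quotient of $R_n$ by the $j$-th power of its maximal ideal is the same quotient of $R_\infty$ for most $n$. The inverse limit of these quotients acts on $M_\infty$, so it is $R_\infty$ itself. Now (\ref{eq:Rn}) gives $R_\infty/(t)=R^\dagger$.
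\end{proof}

\subsection{Proof of theorem~\ref{thm:main}}
Apply lemma~\ref{lem:geometry} with $A'=R_\infty^+$. The map $\cX\to\Spec P$ is a projective, generically finite morphism of regular schemes. Let $\cK$ be its relative dualizing line bundle, and let $J\in H^0(\cX,\cK)$ be the Jacobian section. The zero scheme of $J$ is defined by the Fitting ideal of $\Omega_{\cX/P}$. By the adjunction formula for $Y$, the bundle $\cK$ has degree $2e_v-2\ge0$ on the factor indexed by $v$. So neither $\OO_\cX$ nor $\cK$ has higher cohomology, and Grothendieck duality gives
$$R\!\Hom_P(R_\infty^+,P)=H^0(\cX,\cK).$$
The right side lies in degree zero. Hence $R_\infty^+$ is free over $P$, with dualizing module $H^0(\cX,\cK)$. Under this identification the trace map of $R_\infty^+/P$ corresponds to $J$ (Tate's formula for the different; see the chapter ``Discriminants and Differents'' of \cite{Stacks}).

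\emph{Part (1).} The ring $R_\infty=R_\infty^+[W]$ is Cohen--Macaulay, so $R^\dagger=R_\infty/(t)$ is finite free over $\OO$. The same then holds for $R$. The ring $R_\infty[1/2]$ is regular, and $M_\infty$ is a faithful maximal Cohen--Macaulay module. As in \cite{Diamond}, it follows that $M_\infty[1/2]$ is locally free of positive rank. So $H^\dagger[1/2]$ is faithful over $R^\dagger[1/2]$, and $H$ is faithful over $R$. The surjection $R\to\T$ is therefore an isomorphism.

\emph{Part (3).} The rings $R$, $R^\dagger$, $R_\infty$ and $R_\infty^+$ all have the same type. By lemma~\ref{lem:geometry} it is $\dim H^0(Y,\cK)=\prod_{S_0}(2e_v-1)$. If $S_0$ contains a finite place, then $\T$ is not even Gorenstein. Otherwise, the only singular factors of $R_\infty^+$ come from real places. Each is the hypersurface of matrices with trace $0$ and determinant $-1$. So $R_\infty$ is a complete intersection, and hence so are $R^\dagger$ and $R$.

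\emph{Part (2).} Extend the character $R\to\OO$ of $f$ to $\lambda:R^\dagger\to\OO$, and put $\beta_i=\lambda(X_i)$. Since $\beta_i\ne\beta_i^{-1}$, multiplicity one shows that the generalized $\lambda$-eigenspace of $H^\dagger[1/2]$ is a line.

By proposition~\ref{prop:patch}, the module $M_\infty^+$ is free over $P$ and self-dual. It is locally free on the regular scheme $\cU$, which contains the generic point of $\lambda$. Since $M_\infty^+/(t)$ has length one at that point, $M_\infty^+$ has rank one, and $\cU\to\Spec P$ is \'etale there. Extend $M_\infty^+|_\cU$ to a line bundle $\cL$ on $\cX$. The complement of $\cU$ has codimension at least two in both $\cX$ and $\Spec R_\infty^+$, so
$$M_\infty^+=H^0(\cU,\cL)=H^0(\cX,\cL).$$
Self-duality says that $M_\infty^+\cong\Hom_{R_\infty^+}(M_\infty^+,H^0(\cX,\cK))$. This gives an isomorphism
$$\cL\otimes\cL\cong\cK$$
over $\cU$, and hence over $\cX$. Thus $\cL$ has degrees $e_v-1$. By lemma~\ref{lem:geometry}, $H/\m H=M_\infty^+\otimes k=H^0(Y,\cL)$ has dimension $\prod_{S_0}e_v$.

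\emph{Part (4).} For $a,b\in M_\infty^+$, write $ab$ for their product in $H^0(\cX,\cK)$. The perfect $P$-valued pairing on $M_\infty^+$ is
$$(a,b)=\mathrm{Tr}(ab/J),$$
where the trace is taken between the fraction fields of $R_\infty^+$ and $P$. Let $x\in\cX(\OO)$ be the point above $\lambda$. Complete $P$ at the prime ideal $(t)$. As $\cU\to\Spec P$ is \'etale at the generic point of $\lambda$, the algebra $R_\infty^+$ then splits off a factor of rank one, and $J(x)\ne0$. Hence the induced pairing on $(H^\dagger)^+=M_\infty^+/(t)$ satisfies
$$(\pr a,\pr b)=a(x)b(x)/J(x).$$
Since $\cL$ is globally generated, the numerators generate $x^*\cK$. Trivializing $x^*\cK$, we conclude that
$$\eta\bigl((H^\dagger)^+\bigr)=(J(x))=\Fitt x^*\Omega_{\cX/P}.$$

Suppose that $W\neq1$, and remove the superscript $+$. As $H^\dagger$ is free over $\OO[W]$, its $W$-invariants are twice its projection to the invariant subspace. So the left side is multiplied by $2$. On the right side $\cX$ is replaced by $\cX\otimes\OO[W]$. This adds one generator $dw$ and one relation $2\,dw=0$ to a square presentation, so the right side is also multiplied by $2$. In all cases, then, proposition~\ref{prop:patch} gives
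$$\eta(H^\dagger)=\Fitt\Phi^\dagger,$$
where $\Phi^\dagger$ is the cotangent module at $x$ of $\cY\times_\cA\Spec R^\dagger$.

It remains to remove the variables $X_i$. The module $\Phi_f$ is finite, because $R[1/2]=\T[1/2]$ is reduced. Adjoining $X_i$ adds a generator $dX_i$ and one relation, in which $dX_i$ has the non-zero coefficient $\beta_i-\beta_i^{-1}$. This multiplies the Fitting ideal by $\beta_i-\beta_i^{-1}$. On the module side, adjoining $X_i$ replaces a lattice $N$ by $N\oplus X_iN$. A primitive eigenvector $v\in N$ is replaced by $(X_i-\beta_i^{-1})v$, which is $\beta_i-\beta_i^{-1}$ times the projection of $v$, while the projection of $N\oplus X_iN$ equals that of $N$. So the congruence ideal is multiplied by the same factor. Cancelling these factors gives $\eta(H)=\Fitt\Phi_f$.
\hfill$\square$

\section{The tangent space of $R_E$}

We return to the elliptic curve $E$, and take $\OO=\Z_2$. The image of $\rhobar$ is $\GL_2(\F_2)$. Its three involutions, together with $0$, form a submodule $V\subset\g$. We identify $V$ with $E[2]$ by sending an involution to its non-zero fixed vector. Writing $\F_4\subset\g$ for the algebra generated by the elements of order three, and $\g^0$ for the matrices of trace zero, we have
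$$\g=\F_4\oplus V,\qquad\g^0=\F_2\oplus V .$$
The kernel of $H^1(G_F,\g^0)\to H^1(G_F,\g)$ is spanned by the scalar class $\chi_K$ of $K/F$. Let $\kappa_v\subset H^1(G_v,V)$ be the image of the Kummer map of $E$.

\begin{lemma}\label{lem:flat}
Let $v$ be supersingular. A class $(\chi,\xi)\in H^1(G_v,\F_2)\oplus H^1(G_v,V)$ defines a flat deformation if and only if $\chi$ is unramified and $\xi\in\kappa_v$.
\end{lemma}

\begin{proof}
Inertia acts on $E[2]$ through a group of order three. So the unramified classes of $H^1(G_v,\g)$ lie in $H^1(G_v,\F_4)$, and $\dim\kappa_v=d_v$. Unramified classes are flat. In view of (\ref{eq:FL}), it suffices to show that $\kappa_v\subset H^1_{\rm fl}$. We may check this after an unramified extension, so we assume that $F'=F_v(E[2])$ is a totally ramified cyclic cubic extension of $F_v$.

The group $\F_4^\times$ now acts on $\rhobar|_{G_v}$ by automorphisms, and so it acts on the sequence (\ref{eq:FL}). A generator acts on the two graded pieces of $D_v$ by the two primitive cube roots of unity. Hence $\End D_v/\Fil^0$ has no invariants, while $H^0(G_v,\g)=\F_4$ is invariant. It follows that $H^1_{\rm fl}\cap H^1(G_v,V)$ has dimension $d_v$.

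Classes in this subspace, and classes in $\kappa_v$, give finite flat group schemes killed by $2$. By Fontaine's bound \cite{Fontaine}, the ramification groups $G_v^u$ with $u>1$ act trivially on such group schemes. Identify $H^1(G_v,V)$ with the group of equivariant homomorphisms $F'^\times\to V$. Then both subspaces consist of homomorphisms that are trivial on the fourth higher unit group $U^4$ of $F'$. The group $F'^\times/F'^{\times2}U^4$ has graded pieces $\Z/2$, $U^1/U^2$ and $U^3/U^4$, and $\Gal(F'/F_v)$ acts trivially on the first and the last. So these homomorphisms form a space of dimension $d_v$, and both subspaces are equal to it.
\end{proof}

Let $\Tan$ be the space of $\F_2[x]/(x^2)$-valued points of $R_E$. It is dual to $\Phi_E/2\Phi_E$. For $v\in S$, let $M_v\subset H^1(G_v,\g^0)$ be the space of classes whose deformation is flat (if $v$ is supersingular), or admits a lift of the distinguished line satisfying (\ref{eq:shape}). Put $M_v'=M_v\cap H^1(G_v,\F_2)$, and let $M_v''$ be the projection of $M_v$ to $H^1(G_v,V)$. Let $\Sel$, $\Sel'$ and $\Sel''$ be the Selmer groups defined by these three families of conditions. Let $l_v$ be the dimension of the space of admissible lifts of the line on the trivial deformation, with $l_v=0$ if $v$ is supersingular. Forgetting the lines gives
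\begin{equation}\label{eq:tan}
\dim\Tan=\dim\Sel-1+\sum_{v\in S}l_v .
\end{equation}

\begin{lemma}\label{lem:bound}
If $\omega$ is the number of primes that divide $\n$ or are ordinary primes above $2$, then
$$\dim\Tan\ \ge\ \dim\Sel''+\omega-1\ \ge\ \dim\Sel_2(E/F)+t-1 .$$
\end{lemma}

\begin{proof}
The map $\Sel\to\Sel''$ has kernel $\Sel'$. By Poitou--Tate duality, the dimension of its cokernel is at most that of the dual Selmer group of $\Sel'$. The Greenberg--Wiles formula for $\F_2$ and (\ref{eq:tan}) therefore give
$$\dim\Tan\ge\dim\Sel''-1+\sum_{v\in S}(\dim M_v'-1+l_v).$$
The space $M_v'$ contains the restriction of $\chi_K$, and it contains the unramified character if $v$ is finite. So the term at a supersingular prime is non-negative. At a real place, either $\chi_K$ is non-trivial, or $\rhobar|_{G_v}$ is trivial and $l_v=1$; again the term is non-negative.

Let $v$ be one of the $\omega$ remaining primes. If $\rhobar$ is ramified at $v$, then so is $\chi_K$, and $\dim M_v'\ge2$. If $\rhobar$ is unramified at $v$, let $(b_1,b_2)$ be a basis adapted to the line. The line spanned by $b_1+xb_2$ is stable, and $G_v$ acts on it and on the quotient by the same unramified character. So $l_v=1$. In either case the term is at least $1$. This proves the first inequality.

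For the second, let $v\in S$ be a place that is not supersingular, and let $L\subset E[2]$ be its line. Deforming the cocycle $\beta$ in (\ref{eq:shape}) gives classes with values in the line spanned by $1+\iota$, where $\iota$ is the involution fixing $L$. So $M_v''$ contains the image of $Z_v(\F_2)$ under $H^1(G_v,L)\to H^1(G_v,E[2])$. We compare this image with $\kappa_v$.

If $v$ is real, a Kummer class has the form $cP-P$, where $c$ is complex conjugation. It lies on the circle $(c-1)E(\mathbf C)$, whose $2$-torsion is $L$. So $\kappa_v\subset M_v''$. If $v$ is ordinary, the connected-\'etale sequence shows that $\kappa_v\cap M_v''$ has codimension at most one in $\kappa_v$.

If $v\mid\n$, Tate's uniformization shows that the image of $\kappa_v$ in $H^1(G_v,E[2]/L)$ is unramified, and that it is zero if the reduction is split. It is also zero if $c_v$ is odd. Indeed, the non-zero unramified class then has non-zero cup product with the Tate parameter, so it does not lift to $H^1(G_v,E[2])$. Thus the codimension is at most one, and it is zero at the $t$ primes of corollary~\ref{cor:selmer}.

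Together with lemma~\ref{lem:flat}, this shows that $\Sel_2(E/F)\cap\Sel''$ has codimension at most $\omega-t$ in $\Sel_2(E/F)$.
\end{proof}

Corollary~\ref{cor:selmer} follows at once from this lemma and part (1) of theorem~\ref{thm:degree}.

\medskip

\noindent{\bf Proof of part (2) of theorem~\ref{thm:degree}.}
Suppose that $m_E(\dd)$ is odd. By part (1), $\Tan=0$. Lemma~\ref{lem:bound} gives $\omega=1$, so $\n=v_1$ and every prime above $2$ is supersingular. Equation (\ref{eq:tan}) gives $l_v=0$ for all $v$, since $\chi_K\in\Sel$. So $\rhobar$ is non-trivial at every real place. Thus (a), (b) and (c) hold.

Now assume (a), (b) and (c). Since $c_{v_1}$ is odd, $m_E(\dd)$ is odd if and only if $\Tan=0$. We compute $\Tan$ exactly. At $v_1$ and at the real places, an element of inertia acts on the line spanned by $b_1+xb_2$ by $1+x$, so $l_v=0$. At a real place, $H^1(G_v,V)=0$ and $M_v'=H^1(G_v,\F_2)$. At $v_1$ we also have $M_v'=H^1(G_v,\F_2)$. The space $M_{v_1}''$ is the image of $H^1(G_{v_1},L)$, which is one-dimensional and so equals $\kappa_{v_1}$. The primes above $2$ are covered by lemma~\ref{lem:flat}.

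Hence $M_v=M_v'\oplus\kappa_v$ for every $v\in S$, and $\Sel=\Sel'\oplus\Sel_2(E/F)$. The group $\Sel'$ consists of the quadratic characters unramified outside $v_1\infty$. It is the direct sum of $\langle\chi_K\rangle$ and the group of quadratic characters of the narrow class group $\mathrm{Cl}^+_F$. Therefore
$$\Tan\cong\Hom(\mathrm{Cl}_F^+,\F_2)\oplus\Sel_2(E/F),$$
and this vanishes exactly when (d) and (e) hold.
\hfill$\square$

\section{Further remarks}

For prime level over $\Q$, Calegari and Emerton \cite{CE} give three separate arguments to show that $\T\ne\Z_2$: one when $\rhobar$ is totally real, one when it is unramified at $2$, and one when it is ordinary and ramified at $2$. Each case corresponds to a term in the proof of lemma~\ref{lem:bound}. In the first two, the line at $\infty$ or at $2$ can move while the representation stays fixed. In the third, the local condition at $2$ admits a ramified quadratic twist. The first case also shows why theorem~\ref{thm:degree} is stated in terms of $R_E$ rather than $R$. When $S_0$ is non-empty the ring $R_E$ is not finite over $\Z_2$, so it is not a Hecke algebra, and yet its cotangent module computes the degree.

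Our results say nothing about curves with additive reduction or with a rational point of order two. In the latter case the group $H^0(G_F,\g)$ is larger than the scalars, and the cohomology of the Shimura curve no longer localizes to one degree. Both the count in lemma~\ref{lem:generators} and the freeness in lemma~\ref{lem:modules} would have to be replaced.

The prime $v_1$ is used mainly through $(*)$. This keeps $K$ apart from the cyclotomic tower and from the fields of elliptic points. Condition (B) is used only in subsection~\ref{ss:ss} and in lemma~\ref{lem:flat}. To remove it, one would want an analogue of lemma~\ref{lem:geometry} for a resolution of Kisin's moduli space of finite flat models \cite{Kisin}.

\end{document}
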